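\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Out}{\operatorname{Out}}

\begin{document}

\title{Ascending HNN-extensions of hyperbolic groups are Hopfian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every ascending HNN-extension of a hyperbolic group, with or without torsion, is Hopfian.
This confirms a conjecture of Sapir and Wise \cite[Conjecture 1.3]{SW}.
The main step is to show that the one-ended pieces of an ascending HNN-extension do not depend on how the group is written as such an extension.
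\end{abstract}

\maketitle

\section{Introduction}

A group is \emph{Hopfian} if it is not isomorphic to a proper quotient of itself.
Given an injective endomorphism $\varphi$ of a group $H$, the group
\[
G=\langle H,t \mid t^{-1}ht=\varphi(h),\ h\in H\rangle
\]
is called an \emph{ascending HNN-extension} of $H$.
In 2002, Sapir and Wise \cite[Conjecture~1.3]{SW} made the following conjecture.

\begin{itemize}
\item Every ascending HNN-extension of a hyperbolic group is Hopfian.
\end{itemize}

J.~Kim, J.~Kim and Y.~Lee \cite[Question~3.1]{KKL} recently asked whether a counterexample could be produced by a recipe from \cite{SW}.

Hyperbolic groups themselves are Hopfian, by Sela \cite{Sela99} in the torsion-free case and by Weidmann and Reinfeldt \cite{WR} in general.
However, the Hopf property is easily lost under basic constructions.
J.~Kim and D.~Lee \cite{KL} answered a question of Osin by constructing a non-Hopfian group which is hyperbolic relative to a Hopfian subgroup (see also \cite{KAL}).
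There are also non-Hopfian ascending HNN-extensions of finitely generated residually finite groups \cite{SW} and of finitely presented Hopfian groups \cite{KKL}.
On the positive side, Geoghegan, Mihalik, Sapir and Wise \cite{GMSW} proved the conjecture for free groups.
Borisov and Sapir \cite{BS} showed that ascending HNN-extensions of finitely generated linear groups are residually finite, and hence Hopfian by Mal'cev's theorem.
In view of the recently announced hyperbolic groups that are not residually finite \cite{OAI}, or even sofic \cite{ST}, this route cannot lead to the full conjecture.

Another source of Hopfian groups is the class of equationally noetherian groups.
It contains all hyperbolic groups \cite{WR}, and all groups hyperbolic relative to equationally noetherian subgroups \cite{GH}.
If $H$ is hyperbolic, then it follows quickly that an epimorphism $\psi\colon G\to G$ with $\psi(H)\le H$ is injective.
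The difficulty is that $G$ may be an ascending HNN-extension in infinitely many ways, and $\psi$ need not preserve the given one.
So we must compare different decompositions of $G$.

We call a homomorphism $\xi\colon G\to\Z$ \emph{ascending} if $G=\langle B,s\rangle$, where $B\le\ker\xi$ is finitely generated, $\xi(s)=1$ and $s^{-1}Bs\le B$.
We call $B$ a \emph{base} for $\xi$.
In this case
\begin{equation}\label{eq:union}
\ker\xi=\bigcup_{k\ge0}s^kBs^{-k},
\end{equation}
and $G$ is an ascending HNN-extension of $B$.
Consider the subgroups $\langle R,r\rangle$ of $G$ such that $R\le\ker\xi$ is finitely generated and one-ended, $\xi(r)>0$ and $r^{-1}Rr\le R$.
The maximal ones among them are called the \emph{pieces} of $(G,\xi)$.
Finally, a group has \emph{bounded torsion} if the orders of its finite subgroups are bounded.

We can now state our main result, which proves the conjecture of Sapir and Wise.

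\begin{theorem}\label{thm:main}
Every ascending HNN-extension of a hyperbolic group is Hopfian.
More precisely, let $G$ be an ascending HNN-extension of a finitely generated group $H$ with bounded torsion.
\begin{enumerate}[\rm (i)]
\item The pieces of $(G,\xi)$ are the same for all ascending homomorphisms $\xi\colon G\to\Z$. We call them the pieces of $G$.
\item If every piece of $G$ is residually equationally noetherian and has finitely many conjugacy classes of finite subgroups, then $G$ is Hopfian.
\item If $H$ is hyperbolic, then every piece of $G$ is residually hyperbolic and has finitely many conjugacy classes of finite subgroups.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}[(1)]
\item Part (ii) also applies to groups $H$ which are not hyperbolic.
For instance, let $H$ be a free product of finitely many finitely generated torsion-free groups, each of which is hyperbolic or linear over some field.
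By Lemma~\ref{lem:stab} and Corollary~\ref{cor:pieces}, every piece is an ascending HNN-extension of a one-ended hyperbolic or linear group.
So $G$ is Hopfian by (ii), Proposition~\ref{prop:oneended} and \cite{BS}.
\item There are no pieces precisely when $H$ is virtually free.
Thus (i) shows that if one base of $G$ is virtually free, then so is every base.
For free groups this goes back to \cite{GMSW}, as does the strategy of studying the bases $\psi^n(H)$.
\end{enumerate}
\end{remark}

The rest of the paper is arranged as follows.
Section~\ref{sec:prelim} collects the known results that we use.
In Section~\ref{sec:i}, we attach a second cohomology class to one ascending homomorphism, and show that it vanishes on the bases of all the others.
This gives (i).
The vanishing rests on a relative, homological version of the coherence theorem of Feighn and Handel \cite{FH}.
We follow their idea of folding a pair of graphs of minimal relative rank, but we measure rank by von Neumann dimension in order to allow torsion and arbitrary vertex groups.
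Related uses of $L^2$-methods appear in the work of Linnell \cite{Linnell} on accessibility and of Jaikin-Zapirain and Linton \cite{JL} on coherence.
In Section~\ref{sec:ii}, we use (i) to map all the groups $\psi^n(H)$ to a single equationally noetherian group, and we deduce (ii).
In Section~\ref{sec:iii}, we prove (iii) by a Dehn filling adapted to the JSJ decomposition.
Fillings of this kind were used by Levitt and Minasyan \cite{LM} to study outer automorphism groups.

\section{Preliminaries}\label{sec:prelim}

One-ended groups are always assumed to be finitely generated.
Graphs are oriented and may have loops and multiple edges, and group actions on graphs preserve the orientation.
The stabilizer of $x$ in a group $G$ is denoted by $G_x$.
We write $C_0(\Gamma)$ and $C_1(\Gamma)$ for the chain groups of a graph $\Gamma$ with coefficients in $\C$.

A $1$-chain in a forest is determined by its boundary.
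Hence a map from the vertices of a graph to the vertices of a forest extends uniquely to a chain map, provided that it sends adjacent vertices into a common component.
We denote the extension by the same letter.

\subsection{Equationally noetherian groups}

A group $E$ is \emph{equationally noetherian} if every subset $S$ of a finitely generated free group has a finite subset $S_0$ such that each homomorphism from the free group to $E$ which kills $S_0$ also kills $S$.
This property passes to subgroups and to finite direct products.

\begin{theorem}[{\cite[Corollary 6.13]{WR}, \cite[Theorem D]{GH}}]\label{thm:EN}
Hyperbolic groups are equationally noetherian.
So is every finitely generated group which is hyperbolic relative to finitely many equationally noetherian subgroups.
\end{theorem}

In particular, the fundamental group of a finite graph of finitely generated equationally noetherian groups with finite edge groups is equationally noetherian.

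\begin{lemma}\label{lem:chain}
Let $E$ be equationally noetherian, and let $A_0\to A_1\to\cdots$ be epimorphisms of finitely generated groups.
For all large $n$, every homomorphism $A_n\to E$ factors through $A_{n+1}$.
\end{lemma}

\begin{proof}
Map a finitely generated free group onto $A_0$, and apply the definition to the union of the kernels of the resulting maps onto the groups $A_n$.
\end{proof}

\subsection{Splittings over finite subgroups}

\begin{theorem}[\cite{Stallings,Linnell}]\label{thm:access}
A finitely generated group with bounded torsion acts on a tree with finitely many orbits, so that each edge stabilizer is finite and each vertex stabilizer is finite or one-ended.
\end{theorem}

We call such a tree a \emph{terminal tree}.
Every finite or one-ended subgroup fixes a vertex of it.
If a hyperbolic group acts on a tree with finitely many orbits and quasiconvex edge stabilizers, then the vertex stabilizers are quasiconvex \cite[Proposition~1.2]{Bow98}.
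In particular, the vertex stabilizers in a terminal tree of a hyperbolic group are hyperbolic.

\subsection{Von Neumann rank}

For a group $B$, let $\U=\U(B)\supseteq\C B$ be the algebra of operators affiliated to the von Neumann algebra of $B$.
We refer to \cite[Chapters 6 and 8]{Luck} for the following facts.
The ring $\U$ is von Neumann regular, so every finitely generated submodule of a projective $\U$-module is a direct summand.
The dimension $\dim$ of $\U$-modules is additive in exact sequences, and is positive on non-zero finitely generated projective modules.
For a finitely generated $\C B$-module $M$, put $\rk M=\dim(\U\otimes_{\C B}M)$.

\begin{enumerate}[(R1)]
\item The function $\rk$ is additive on direct sums. If $M_1\to M_2\to M_3\to0$ is exact, then $\rk M_2\le\rk M_1+\rk M_3$.
\item For every subgroup $L\le B$ we have $\rk\C[B/L]=1/|L|$, where $1/\infty=0$.
\item If $M$ is finitely generated projective and $0\ne z\in M$, then $\rk(M/\C Bz)<\rk M$.
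\end{enumerate}

\begin{lemma}\label{lem:cone}
Let $\partial\colon M_1\to M_0$ and $\partial'\colon M_1'\to M_0'$ be maps of finitely generated $\C B$-modules.
Let $q$ be a chain map from the first to the second which is bijective on cokernels and surjective on kernels.
If $z\in\ker\partial$ and $qz=0$, then
\[
\rk M_1'-\rk M_0'\le\rk(M_1/\C Bz)-\rk M_0 .
\]
\end{lemma}

\begin{proof}
Consider the sequence
\[
M_1/\C Bz\xrightarrow{\ (q,\partial)\ }M_1'\oplus M_0\xrightarrow{\ \partial'-q\ }M_0'\longrightarrow0 .
\]
It is exact at $M_0'$, because $q$ is surjective on cokernels.
If $\partial'x'=qy$, then $y=\partial x$ for some $x$, because $q$ is injective on cokernels.
Moreover, $x'-qx\in\ker\partial'=q(\ker\partial)$.
So the sequence is exact in the middle, and (R1) applies.
\end{proof}

\subsection{One-ended hyperbolic groups}

The next four theorems are needed only in Section~\ref{sec:iii}.
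The first is due to Sela in the torsion-free case and to Moioli in general.

\begin{theorem}[\cite{Sela97,Moioli}]\label{thm:cohopf}
Every injective endomorphism of a one-ended hyperbolic group is surjective.
\end{theorem}

The second describes Bowditch's canonical JSJ tree \cite{Bow98}, in the bipartite form used by Guirardel and Levitt.

\begin{theorem}[{\cite{Bow98}, \cite[Section 5]{Levitt}, \cite[Sections 3 and 4]{GL}}]\label{thm:JSJ}
Let $R$ be a one-ended hyperbolic group which is a normal subgroup of a group $P$.
Then $P$ acts on a tree $J$, possibly a point, with the following properties.
\begin{enumerate}[\rm (a)]
\item The group $R$ has finitely many orbits, and $R_e$ is two-ended for every edge $e$.
\item Every edge joins a vertex $w$ with $R_w$ two-ended to a vertex $v$ with $R_v$ non-elementary.
If $e$ and $e'$ are distinct edges at such a vertex $v$, then $R_e\cap R_{e'}$ is finite.
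\item If $R_v$ is non-elementary, then either the image of $P_v$ in $\Out(R_v)$ is finite, or $R_v$ is virtually a free group or a surface group.
\end{enumerate}
\end{theorem}

The third is a special case of Wise's theorem on quasiconvex hierarchies.

\begin{theorem}[{\cite[Theorem 13.3]{Wise}}]\label{thm:wise}
Let $W$ be the fundamental group of a finite graph of groups with two-ended edge groups, in which each vertex group is virtually a free group or a surface group.
If $W$ is hyperbolic, then it is residually finite.
\end{theorem}

The fourth is the Dehn filling theorem, applied to a hyperbolic group.

\begin{theorem}[{\cite[Theorem 7.11]{Bow12}, \cite[Theorem 1.1, Corollary 1.2]{Osin}}]\label{thm:filling}
Let $W_1,\dots,W_k$ be an almost malnormal family of infinite quasiconvex subgroups of a hyperbolic group $R$, and let $1\ne g\in R$.
There is a finite subset of $R\setminus\{1\}$ such that, for all finite-index normal subgroups $D_i\trianglelefteq W_i$ disjoint from this subset, the quotient $R/\langle\!\langle D_1,\dots,D_k\rangle\!\rangle$ is hyperbolic and $g$ has non-trivial image in it.
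\end{theorem}

\section{Proof of Theorem~\ref{thm:main}{\rm (i)}}\label{sec:i}

Let $G$ be as in Theorem~\ref{thm:main}.
By \eqref{eq:union}, every finite subgroup of $G$ is conjugate into every base.
So $G$ has bounded torsion, and every base has a terminal tree.
Let $m$ be the least common multiple of the orders of the finite subgroups of $G$.

In this section $\chi\colon G\to\Z$ is an arbitrary ascending homomorphism, and $H$ is a base for it.
Thus $G=\langle H,t\rangle$, where $\chi(t)=1$ and $\varphi(h)=t^{-1}ht$ defines an injective endomorphism of $H$.

\subsection{The pieces as stabilizers}

Let $T$ be a terminal tree of $H$.
For each vertex $x$, the group $\varphi(H_x)$ is finite or one-ended, so it fixes a vertex.
Hence there is a self-map $f_0$ of the vertex set of $T$ with $f_0(hx)=\varphi(h)f_0(x)$ for all $h\in H$.

Let $X=G\times_HT$.
This is a $G$-forest with finite edge stabilizers, and its components are copies of $T$ indexed by $G/H$.
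The \emph{height} of $[g,x]\in X$ is $\chi(g)$.
Since $ht=t\varphi(h)$, the formula
\[
f[g,x]=[gt,f_0(x)]
\]
defines a $G$-equivariant self-map of the vertex set of $X$.
It raises height by one and sends the component $gH$ into the component $gtH$.
Let $V$ be the $G$-set obtained from the vertex set of $X$ by identifying each $x$ with $f(x)$.
Two vertices $x$ and $x'$ have the same image in $V$ if and only if $f^i(x)=f^j(x')$ for some $i,j\ge0$.

\begin{lemma}\label{lem:stab}
For every $v\in V$ we have $G_v=\langle R,r\rangle$, where $R$ is the stabilizer of a vertex of $X$, $\chi(r)>0$ and $r^{-1}Rr\le R$.
In particular, $G_v\cap\ker\chi=\bigcup_{k\ge0}r^kRr^{-k}$, and either $G_v$ is virtually cyclic or $R$ is one-ended.
\end{lemma}

\begin{proof}
The map $f$ acts on the finite set of $G$-orbits of vertices of $X$.
So $v$ has a representative $x$ whose orbit is periodic, say with least period $n$.
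Write $f^n(x)=rx$ and $R=G_x$.
Then $\chi(r)=n$, $R\le G_{rx}=rRr^{-1}$, and $\langle R,r\rangle$ fixes $v$.

Conversely, if $g\in G_v$, then $f^i(gx)=f^j(x)$ for some $i$ and $j$.
After increasing both, we may assume that $n$ divides $j$, and then $n$ divides $i$.
So $gr^{i/n}x=r^{j/n}x$, which gives $g\in\langle R,r\rangle$.
\end{proof}

Put $\Pi=C_1(X)$.
This is a projective $\C G$-module, since edge stabilizers are finite.

\begin{lemma}\label{lem:exact}
The following sequence of $\C G$-modules is exact, where $\varepsilon$ is the augmentation:
\begin{equation}\label{eq:exact}
0\longrightarrow\Pi\xrightarrow{\ 1-f\ }\Pi\xrightarrow{\ \partial\ }\C[V]\xrightarrow{\ \varepsilon\ }\C\longrightarrow0 .
\end{equation}
\end{lemma}

\begin{proof}
Since $X$ is a forest, the sequence $0\to C_1(X)\to C_0(X)\to\C[G/H]\to0$ is exact.
The map $1-f$ is injective on each term, as one sees by looking at the lowest height in the support of an element.
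Its cokernel on $C_0(X)$ is $\C[V]$.
By \eqref{eq:union}, for all $g,g'\in G$ there are $i,j\ge0$ with $gt^iH=g't^jH$.
So its cokernel on $\C[G/H]$ is $\C$.
Now apply the snake lemma.
\end{proof}

\begin{lemma}\label{lem:unique}
Let $S\le G$ be one-ended.
Then $H^0(S;\Pi)=H^1(S;\Pi)=0$, and at most one point of $V$ has a finite $S$-orbit.
If $S$ fixes $v\in V$ and $r^{-1}Sr\le S$, then $r$ fixes $v$.
\end{lemma}

\begin{proof}
Since $S$ is one-ended, $H^0(S;\C S)=H^1(S;\C S)=0$.
Both functors commute with direct sums because $S$ is finitely generated, so they vanish on $\Pi$.
By \eqref{eq:exact}, it follows that $H^0(S;\ker\varepsilon)=0$.
The same holds for the finite-index subgroups of $S$, which are also one-ended.
If $v$ and $v'$ have finite orbits, then such a subgroup fixes $v-v'\in\ker\varepsilon$, and so $v=v'$.
For the last assertion, the one-ended group $r^{-1}Sr$ fixes both $v$ and $r^{-1}v$.
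\end{proof}

\begin{corollary}\label{cor:pieces}
The pieces of $(G,\chi)$ are exactly the stabilizers $G_v$, $v\in V$, which are not virtually cyclic.
They form finitely many conjugacy classes, and every one-ended subgroup of $\ker\chi$ lies in one of them.
\end{corollary}

\begin{proof}
A one-ended subgroup $R\le\ker\chi$ is conjugate into $H$, so it fixes a vertex of $X$ and hence a point $v\in V$.
If $r^{-1}Rr\le R$, then $\langle R,r\rangle\le G_v$ by Lemma~\ref{lem:unique}.
By Lemma~\ref{lem:stab}, each stabilizer which is not virtually cyclic is itself of the form $\langle R,r\rangle$ allowed in the definition of pieces.
By Lemma~\ref{lem:unique}, none of these stabilizers properly contains another.
Finally, $G$ has finitely many orbits on $V$.
\end{proof}

\subsection{A finiteness property}

Let $c\in H^2(G;\Pi)=\operatorname{Ext}^2_{\C G}(\C,\Pi)$ be the class of the extension \eqref{eq:exact}.
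The goal of this subsection is the following.

\begin{proposition}\label{prop:finite}
For every finitely generated subgroup $B\le G$, there is a finitely generated $\C B$-submodule $\Pi'\subseteq\Pi$ such that $c|_B$ lies in the image of $H^2(B;\Pi')\to H^2(B;\Pi)$.
\end{proposition}

Fix $B$.
Ranks in this subsection are taken over $B$.

\begin{definition}
A \emph{flow graph} is a $B$-graph $\Gamma$, with finitely many orbits of vertices and edges and with finite edge stabilizers, equipped with the following data.
\begin{enumerate}[(F1)]
\item An equivariant map $p$ from the vertices of $\Gamma$ to those of $X$, which sends adjacent vertices to adjacent or equal vertices.
\item An invariant subgraph $\Gamma_0$ and an equivariant map $F$ defined on $\Gamma_0$.
It sends a vertex $y$ to a vertex of $\Gamma$ with $pFy=fpy$, and an edge from $y$ to $y'$ to an edge path in $\Gamma$ from $Fy$ to $Fy'$.
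\end{enumerate}
We require that $\Gamma$ become connected when each vertex $y$ of $\Gamma_0$ is identified with $Fy$.
\end{definition}

Flow graphs exist.
To see this, fix a vertex $x$ of $X$.
For each $b$ in a finite generating set of $B$, choose a path in $X$ from $f^i(x)$ to $f^j(bx)$ for suitable $i,j\ge0$.
Let $n$ exceed all these exponents.
Take $\Gamma\subseteq X$ to be the union of the $B$-translates of these paths and of the vertices $x,f(x),\dots,f^n(x)$.
Let $\Gamma_0$ consist of the translates of $x,\dots,f^{n-1}(x)$, and let $F=f$.

Through $p$, each component of a flow graph has a height, and $F$ raises height by one.
Let $V(\Gamma)$ be the vertex set of $\Gamma$ modulo the identifications $y=Fy$, and put
\begin{align*}
\Omega(\Gamma)&=C_1(\Gamma)/(1-F)C_1(\Gamma_0),\\
Z(\Gamma)&=\ker\bigl(\partial\colon\Omega(\Gamma)\to\C[V(\Gamma)]\bigr),\\
\beta(\Gamma)&=\rk\Omega(\Gamma)-\rk\C[V(\Gamma)].
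\end{align*}
The cokernel of this map $\partial$ is $\C$, so $\beta(\Gamma)\ge-1$ by (R1) and (R2).
We shall find a flow graph with $Z(\Gamma)=0$.

\medskip
\noindent\textbf{Claim A.}
\emph{We have $\rk\Omega(\Gamma)=\rk C_1(\Gamma)-\rk C_1(\Gamma_0)$, and hence $\beta(\Gamma)\in\frac1m\Z$.
If $z\in C_1(\Gamma)\setminus C_1(\Gamma_0)$ is supported at a single height, then $\rk(\Omega(\Gamma)/\C Bz)<\rk\Omega(\Gamma)$.}

\begin{proof}
Let $z$ be either $0$ or as in the statement.
For $\lambda\in\C$ with $|\lambda|=1$, put
\[
M_\lambda=C_1(\Gamma)\big/\bigl((1-\lambda F)C_1(\Gamma_0)+\C Bz\bigr).
\]
The map $b\mapsto\lambda^{\chi(b)}b$ is a trace-preserving $*$-automorphism of $\C B$, so twisting a module by it does not change the rank.
Multiplying each edge of height $j$ by $\lambda^j$ induces a bijection $M_1\to M_\lambda$ which is semilinear with respect to this automorphism.
Hence $\rk M_\lambda=\rk M_1$.

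Write $L=\U\otimes C_1(\Gamma)=L_0\oplus L_1$, where $L_0$ comes from the edges of $\Gamma_0$ and $L_1$ from the other edges.
Let $z_1$ be the component of $z$ in $L_1$.
Since $C_1(\Gamma)$ is projective, it embeds in $L$, and so $z_1\ne0$ unless $z=0$.
The module $\U z_1$ is projective.
So there is a left ideal $I$, a direct summand of $\U$, which $u\mapsto uz_1$ maps isomorphically onto $\U z_1$.
For $\lambda\in\C$, define
\[
\mu_\lambda\colon L_0\oplus I\to L,\qquad \mu_\lambda(w,u)=w-\lambda Fw+uz .
\]
The map $\mu_0$ is injective, so it has a left inverse $\nu$.
Then $\nu\mu_\lambda=1-\lambda A$ for an endomorphism $A$ of $L_0\oplus I$ which does not depend on $\lambda$.

The eigenspaces of $A$ form a direct sum inside a module of finite dimension, and each non-zero one has positive dimension.
Hence $A$ has only countably many eigenvalues in $\C$, and $\mu_\lambda$ is injective for some $\lambda$ with $|\lambda|=1$.
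The image of $\mu_\lambda$ vanishes in $\U\otimes M_\lambda$, so
\[
\rk M_1=\rk M_\lambda\le\rk C_1(\Gamma)-\rk C_1(\Gamma_0)-\dim I .
\]
For $z=0$, the reverse inequality holds by (R1), which gives the first assertion in view of (R2).
For $z\ne0$ we have $\dim I>0$, which gives the second.
\end{proof}

\noindent\textbf{Claim B.}
\emph{For every flow graph $\Gamma$, there is a flow graph $\Gamma'$ which is a forest and satisfies $\beta(\Gamma')\le\beta(\Gamma)$.
The inequality is strict if $\Gamma$ contains an embedded circuit not lying in $\Gamma_0$.}

\begin{proof}
Call an equivalence relation $\sim$ on the vertices of $\Gamma$ a \emph{congruence} if it has the following properties.
\begin{enumerate}[(a)]
\item If $y\sim y'$, then $py=py'$.
\item Suppose that $y_1\sim y_1'$, that $y$ is adjacent or equal to $y_1$, and that $y'$ is adjacent or equal to $y_1'$. If $py=py'$, then $y\sim y'$.
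\item If $y\sim y'$ and both lie in $\Gamma_0$, then $Fy\sim Fy'$.
\end{enumerate}
The relation $py=py'$ is a congruence, and so is any intersection of congruences.
Let $\sim$ be the smallest congruence, which is necessarily $B$-invariant.

Let $\Gamma'$ be the graph whose vertices are the classes of $\sim$, where two distinct classes are joined by one edge if they contain adjacent vertices.
By (a) and (b), $p$ induces a locally injective graph map $\Gamma'\to X$.
So $\Gamma'$ is a forest with finite edge stabilizers, and we orient it by means of this map.
Let $q\colon\Gamma\to\Gamma'$ be the quotient map, and put $\Gamma_0'=q(\Gamma_0)$.
By (c), $F$ descends to the vertices of $\Gamma_0'$, and we extend it to edges by geodesics.
Then $\Gamma'$ is a flow graph.
Since it is a forest, $qF=Fq$ holds on chains.
So $q$ induces surjections $\Omega(\Gamma)\to\Omega(\Gamma')$ and $V(\Gamma)\to V(\Gamma')$.

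We show that $q(Z(\Gamma))=Z(\Gamma')$.
Let $\alpha$ be a linear functional on $\Omega(\Gamma')$ which vanishes on $q(Z(\Gamma))$.
Then $\alpha q=u\partial$ for some linear functional $u$ on $\C[V(\Gamma)]$.
Declare $y\approx y'$ if $y\sim y'$ and $u(y)=u(y')$.
This relation satisfies (a), and it satisfies (c) because $u(Fy)=u(y)$.
In the situation of (b), we have $qy_1=qy_1'$ and $qy=qy'$.
So $u(y)-u(y_1)$ and $u(y')-u(y_1')$ are both equal to the value of $\alpha$ on the geodesic from $qy_1$ to $qy$, and (b) holds as well.
By minimality, $\approx$ coincides with $\sim$.
Hence $u$ descends to $V(\Gamma')$, and $\alpha=u\partial$ vanishes on $Z(\Gamma')$, as required.

Lemma~\ref{lem:cone} with $z=0$ now gives $\beta(\Gamma')\le\beta(\Gamma)$.
Suppose that $z$ is the $1$-cycle of an embedded circuit not lying in $\Gamma_0$.
Then $z$ is supported at a single height, and $qz=0$ since $\Gamma'$ is a forest.
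So Lemma~\ref{lem:cone} and Claim~A give $\beta(\Gamma')<\beta(\Gamma)$.
\end{proof}

We next define the \emph{expansion} $\Gamma^+$ of a flow graph $\Gamma$.
For each vertex $y$ outside $\Gamma_0$, add a new vertex $Fy$ with $pFy=fpy$.
For each edge $e$ outside $\Gamma_0$, say from $y$ to $y'$, add a path $Fe$ from $Fy$ to $Fy'$ with new edges and new interior vertices.
If $fpy\ne fpy'$, this path is a copy of the geodesic from $fpy$ to $fpy'$, and $p$ maps it onto that geodesic.
Otherwise it is a single edge.
The action of $B$ extends in the natural way, and we put $(\Gamma^+)_0=\Gamma$.
This is again a flow graph.

\medskip
\noindent\textbf{Claim C.}
\emph{We have $\beta(\Gamma^+)=\beta(\Gamma)$, and the inclusion induces an isomorphism $Z(\Gamma)\to Z(\Gamma^+)$.}

\begin{proof}
We have $\C[V(\Gamma^+)]=\C[V(\Gamma)]\oplus N_0$, where $N_0$ has the interior vertices of the new paths as a basis.
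Use the relation $e=Fe$ to eliminate the last edge of each new path.
This gives $\Omega(\Gamma^+)=\Omega(\Gamma)\oplus N_1$, where $N_1$ has the remaining new edges as a basis.
Modulo the first summands, $\partial$ induces an isomorphism $N_1\to N_0$.
Both assertions follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
The values of $\beta$ are discrete and bounded below, so there is a flow graph $\Gamma$ which minimizes $\beta$.
By Claim~B, we may assume that $\Gamma$ is a forest.
Put $\Gamma^{(0)}=\Gamma$ and $\Gamma^{(k+1)}=(\Gamma^{(k)})^+$.
By Claim~C, each $\Gamma^{(k)}$ minimizes $\beta$.
So by Claim~B, every embedded circuit in $\Gamma^{(k+1)}$ lies in $\Gamma^{(k)}$.
By induction, every $\Gamma^{(k)}$ is a forest.

We deduce that $Z(\Gamma)=0$.
Represent an element of $Z(\Gamma)$ by a chain $z\in C_1(\Gamma)$, so that $\partial z=(1-F)w$ for some $w\in C_0(\Gamma_0)$.
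Choose $N$ greater than all the heights occurring in $z$ and $w$.
Apply $F^{N-j}$ to the part of $z$ at height $j$, for each $j$, and let $z'$ be the sum of the results.
For large $k$, the chain $z'$ lies in $\Gamma^{(k)}$ and equals $z$ in $\Omega(\Gamma^{(k)})$.
The same operation sends $(1-F)w$ to $0$, so $\partial z'=0$ in $C_0(\Gamma^{(k)})$.
Since $\Gamma^{(k)}$ is a forest, $z'=0$.
By Claim~C, $z$ represents $0$ in $Z(\Gamma)$.

Consequently, the sequence
\[
0\longrightarrow C_1(\Gamma_0)\xrightarrow{\ 1-F\ }C_1(\Gamma)\longrightarrow\C[V(\Gamma)]\longrightarrow\C\longrightarrow0
\]
is exact.
The map $p$ induces a morphism from this sequence to \eqref{eq:exact} which is the identity on $\C$.
So $c|_B$ is the image of a class in $H^2(B;C_1(\Gamma_0))$, and we may take $\Pi'=p(C_1(\Gamma_0))$.
\end{proof}

\subsection{Comparing two ascending homomorphisms}

\begin{proposition}\label{prop:fix}
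Let $\xi\colon G\to\Z$ be any ascending homomorphism.
Then every one-ended subgroup $S\le\ker\xi$ fixes a point of $V$.
\end{proposition}

\begin{proof}
Write $G=\langle B,s\rangle$ as in the definition of an ascending homomorphism.
By \eqref{eq:union}, after conjugating $B$ by a power of $s$, we may assume that $S\le B$.

We first show that $c|_B=0$.
Choose representatives for the $G$-orbits of edges of $X$, and let $\Pi_k$ be the span of their translates by the elements of $\xi^{-1}(k)$.
Since $\xi$ vanishes on the finite edge stabilizers, $\Pi=\bigoplus_{k\in\Z}\Pi_k$.
Each $\Pi_k$ is a $B$-submodule, and $s\Pi_k=\Pi_{k+1}$.
Let $c_k\in H^2(B;\Pi_k)$ be the image of $c|_B$ under the projection onto $\Pi_k$.
The module $\Pi'$ of Proposition~\ref{prop:finite} lies in the sum of finitely many $\Pi_k$.
Hence only finitely many $c_k$ are non-zero, and $c|_B$ is the sum of their images in $H^2(B;\Pi)$.

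For a $2$-cocycle $\omega$ on $G$ with values in $\Pi$, the cocycle
\[
(g,g')\mapsto s\cdot\omega(s^{-1}gs,\,s^{-1}g's)
\]
is cohomologous to $\omega$.
Since $s^{-1}Bs\le B$, the same formula defines a homomorphism $H^2(B;\Pi_k)\to H^2(B;\Pi_{k+1})$, which therefore sends $c_k$ to $c_{k+1}$.
As $c_k=0$ for all sufficiently negative $k$, every $c_k$ vanishes.
Thus $c|_B=0$.

Fix $v_0\in V$, and for each $g\in G$ choose $a(g)\in\Pi$ with $\partial a(g)=gv_0-v_0$.
Up to sign, $c$ is represented by the cocycle $\omega$ defined by
\[
(1-f)\,\omega(g,g')=a(g)+ga(g')-a(gg').
\]
On $B$, the cocycle $\omega$ is the coboundary of a map $u\colon B\to\Pi$.
Then $d=a-(1-f)u$ is a $1$-cocycle on $B$ with $\partial d(g)=gv_0-v_0$.
Since $H^1(S;\Pi)=0$, there is $z\in\Pi$ with $d(g)=gz-z$ for all $g\in S$.
It follows that $v_0-\partial z\in\C[V]$ is $S$-invariant.
This element is non-zero because its augmentation is $1$.
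So $S$ has a finite orbit in $V$, which is a single point by Lemma~\ref{lem:unique}.
\end{proof}

Let $\langle R,r\rangle$ be a piece of $(G,\xi)$.
By Proposition~\ref{prop:fix} and Lemma~\ref{lem:unique}, it fixes a point of $V$.
So by Corollary~\ref{cor:pieces}, it lies in a piece of $(G,\chi)$.
Since $\chi$ was arbitrary, every piece of $(G,\chi)$ likewise lies in a piece of $(G,\xi)$.
By maximality, the two collections coincide.
This proves Theorem~\ref{thm:main}(i).

\section{Proof of Theorem~\ref{thm:main}{\rm (ii)}}\label{sec:ii}

We keep the notation $\chi$, $H$, $t$ and $m$, and we assume the hypothesis of (ii).
Let $\psi\colon G\to G$ be an epimorphism, and put $K=\ker\psi$.

Finitely generated abelian groups are Hopfian, so $\psi$ induces an automorphism of the abelianization of $G$.
Hence $K\le[G,G]$, and for each $n\ge0$ there is a homomorphism $\chi_n\colon G\to\Z$ with $\chi_n\psi^n=\chi$.
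Put $H_n=\psi^n(H)$.
Then $\chi_n$ is ascending with base $H_n$, as witnessed by the element $\psi^n(t)$.
The kernel of the epimorphism $\psi\colon H_n\to H_{n+1}$ is $K\cap H_n$.
Since $K\le\ker\chi_n$, it follows from \eqref{eq:union} that
\begin{equation}\label{eq:conj}
\text{every element of $K$ has a conjugate in $K\cap H_n$.}
\end{equation}

Fix a terminal tree $T_n$ of each $H_n$, and let $P_1,\dots,P_k$ represent the conjugacy classes of pieces of $G$.
By part (i) and Corollary~\ref{cor:pieces} applied to $\chi_n$, each vertex stabilizer of $T_n$ is finite or is conjugate in $G$ into some $P_i$.

\begin{proposition}\label{prop:vertex}
The group $K$ is torsion-free and meets every piece trivially.
\end{proposition}

\begin{proof}
Suppose not.
Since $K$ is normal, we may assume that there is $1\ne g\in K$ which has finite order or lies in $P_1$.

The hypothesis allows us to choose, by taking finite direct products, homomorphisms $\rho_i\colon P_i\to E_i$ which are injective on every finite subgroup of $P_i$, where each $E_i$ is finitely generated and equationally noetherian.
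If $g$ has infinite order, we also arrange that $\rho_1(g)\ne1$.

Let $\Sigma$ be the symmetric group on $m$ points.
For each $i$, and for one subgroup $C$ from each conjugacy class of finite subgroups of $P_i$, choose an embedding $\iota_{i,C}\colon C\to\Sigma$ given by a free action.
Put
\[
E=\langle E_1*\cdots*E_k*\Sigma,\ \tau_{i,C}\mid\tau_{i,C}^{-1}\,\rho_i(x)\,\tau_{i,C}=\iota_{i,C}(x),\ x\in C\rangle .
\]
There are finitely many stable letters, so $E$ is equationally noetherian by Theorem~\ref{thm:EN}.

Call a homomorphism from a finite group to $E$ \emph{standard} if it is conjugate in $E$ to an embedding in $\Sigma$ given by a free action.
Any two standard homomorphisms of the same group are conjugate, because any two free actions on $m$ points are isomorphic.
By construction, $\rho_i$ is standard on every finite subgroup of $P_i$.

Fix $n$, and view $H_n$ as the fundamental group of the graph of groups given by $T_n$.
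Map each finite vertex group to $E$ by a standard homomorphism.
Map each one-ended vertex group to $E$ by conjugating it, in any way, into some $P_i$ and then applying $\rho_i$.
The two resulting maps on each edge group are standard, hence conjugate.
So there is a homomorphism $\theta_n\colon H_n\to E$ which agrees with the chosen map on each vertex group, up to conjugation in $E$.

We claim that $\theta_n$ can be chosen to be non-trivial on $K\cap H_n$.
If $g$ has finite order, this follows from \eqref{eq:conj}, since $\theta_n$ is injective on finite subgroups.
Suppose that $g$ has infinite order, so that $g\in P_1\cap\ker\chi_n$.
By part (i), $P_1$ is a piece of $(G,\chi_n)$.
Apply Lemma~\ref{lem:stab} and Corollary~\ref{cor:pieces} to $\chi_n$, $H_n$ and $T_n$.
We obtain a vertex group $A$ of $H_n$ and an element $a\in G$ such that $aAa^{-1}\le P_1$ and $aAa^{-1}$ contains a $P_1$-conjugate $g'$ of $g$.
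On this vertex group we choose the map $h\mapsto\rho_1(aha^{-1})$.
Then $\theta_n$ is non-trivial on $a^{-1}g'a\in K\cap H_n$, which proves the claim.

Thus for every $n$, some homomorphism $H_n\to E$ fails to factor through $H_{n+1}$.
As $E$ does not depend on $n$, this contradicts Lemma~\ref{lem:chain}.
\end{proof}

\begin{proposition}
The group $K$ is trivial.
\end{proposition}

\begin{proof}
Put $\delta_n=\rk C_1(T_n)-\rk C_0(T_n)$, where ranks are taken over $H_n$.
By (R1) and (R2), we have $\delta_n\in\frac1m\Z$ and $\delta_n\ge-1$.
So it is enough to show that $K\ne1$ implies $\delta_{n+1}<\delta_n$ for all $n$.

Suppose that $K\neq1$.
Then $K\cap H_n\ne1$ by \eqref{eq:conj}, and $K\cap H_n$ acts freely on $T_n$ by Proposition~\ref{prop:vertex}.
So the quotient $Y=T_n/(K\cap H_n)$ is a connected $H_{n+1}$-graph which carries a non-zero $1$-cycle $z$.
The orbits in $Y$ correspond to those in $T_n$, with isomorphic stabilizers.
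By (R2), taking ranks over $H_{n+1}$, we get
\[
\rk C_1(Y)-\rk C_0(Y)=\delta_n .
\]

The vertex stabilizers of $Y$ are finite or one-ended, so they fix vertices of $T_{n+1}$.
Hence there is an equivariant map $q$ from the vertices of $Y$ to those of $T_{n+1}$.
Since $T_{n+1}$ is a tree, the induced chain map satisfies the hypotheses of Lemma~\ref{lem:cone}, and $qz=0$.
By that lemma and (R3),
\[
\delta_{n+1}\le\rk\bigl(C_1(Y)/\C H_{n+1}z\bigr)-\rk C_0(Y)<\delta_n.\qedhere
\]
\end{proof}

Therefore $\psi$ is injective, which proves Theorem~\ref{thm:main}(ii).

\section{Proof of Theorem~\ref{thm:main}{\rm (iii)}}\label{sec:iii}

Suppose that $H$ is hyperbolic.
By Lemma~\ref{lem:stab} and Corollary~\ref{cor:pieces}, each piece is an ascending HNN-extension of a one-ended hyperbolic group $R$.
Every finite subgroup of the piece is conjugate into $R$ within the piece, and $R$ has finitely many conjugacy classes of finite subgroups.
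So it remains to prove the following.

\begin{proposition}\label{prop:oneended}
Every ascending HNN-extension $P$ of a one-ended hyperbolic group $R$ is residually hyperbolic.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:cohopf}, we have $P=R\rtimes\Z$.
Let $\pi\colon P\to\Z$ be the projection.
Elements outside $R$ survive under $\pi$, so fix $1\ne g\in R$.

Let $J$ be the tree of Theorem~\ref{thm:JSJ}.
Call a vertex $v$ \emph{rigid} if $R_v$ is non-elementary and $P_v$ has finite image in $\Out(R_v)$.
Collapse all the edges which have no rigid endpoint, and let $J'$ be the resulting $P$-tree.
Call the non-rigid vertices of $J'$ \emph{flexible}.
Every edge of $J'$ joins a rigid vertex to a flexible one.

If $w$ is flexible, then $R_w$ is infinite and quasiconvex in $R$, and it is residually finite by Theorem~\ref{thm:wise}.
The geodesic between two distinct flexible vertices $w$ and $w'$ contains two distinct edges at a rigid vertex, so $R_w\cap R_{w'}$ is finite.
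Thus the groups $R_w$, with one $w$ chosen from each $R$-orbit of flexible vertices, form an almost malnormal family.

For each flexible $w$, let $D_w$ be the intersection of all subgroups of index at most $n$ in $R_w$.
The subgroup $D$ generated by all the $D_w$ is normal in $P$.
We use bars for images in $\overline P=P/D$.
By Theorem~\ref{thm:filling}, we can choose $n$ so large that $\overline R$ is hyperbolic and $\bar g\ne1$.
Note that $\pi$ descends to $\overline P$.

If there is no rigid vertex, then $J'$ is a point and $\overline R$ is finite.
In this case $\overline P$ is virtually cyclic, and we are done.
So assume that there is a rigid vertex.

Since $R$ has finitely many orbits, $\pi(P_x)\ne0$ for every vertex $x$ of $J'$.
If $w$ is flexible, then $\overline{R_w}$ is finite, so $\overline{P_w}$ is two-ended.
If $v$ is rigid, let $Z_v$ be the centralizer of $R_v$ in $P_v$.
Then $\pi(Z_v)\ne0$ by rigidity, and $Z_v\cap R$ is the center of $R_v$, which is finite.
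So $\overline{Z_v}$ is two-ended.

By Theorem~\ref{thm:JSJ}(b), an edge at $v$ is determined by its stabilizer in $R$.
Hence $Z_v$ fixes every edge at $v$, and $\overline{Z_v}$ has finite index in $\overline{P_w}$ for every neighbor $w$ of $v$.
Since $J'$ is connected, all the groups $\overline{Z_v}$ are commensurable.
They are permuted by conjugation in $\overline P$.

Choose $z\in\overline{Z_v}$ with $\pi(z)\ne0$.
For each $x\in\overline P$, there are non-zero integers $a$ and $b$ with $xz^ax^{-1}=z^b$, and applying $\pi$ gives $a=b$.
Since $\overline P$ is finitely generated, $z^N$ is central for some $N>0$.
The group $\overline R$ embeds in $\overline P/\langle z^N\rangle$ as a subgroup of finite index.
So $\overline P/\langle z^N\rangle$ is a hyperbolic quotient of $P$ in which $g$ survives.
\end{proof}

This proves Theorem~\ref{thm:main}(iii).
Combining (ii) and (iii) with Theorem~\ref{thm:EN}, we obtain the first assertion of Theorem~\ref{thm:main}.

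\begin{corollary}
Every ascending HNN-extension of a hyperbolic group is Hopfian. \qed
\end{corollary}

\begin{thebibliography}{99}

\bibitem{BS}
A.~Borisov and M.~Sapir, \emph{Polynomial maps over finite fields and residual finiteness of mapping tori of group endomorphisms}, Invent. Math. \textbf{160} (2005), 341--356.

\bibitem{Bow98}
B.~H.~Bowditch, \emph{Cut points and canonical splittings of hyperbolic groups}, Acta Math. \textbf{180} (1998), 145--186.

\bibitem{Bow12}
B.~H.~Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. \textbf{22} (2012), 1250016.

\bibitem{FH}
M.~Feighn and M.~Handel, \emph{Mapping tori of free group automorphisms are coherent}, Ann. of Math. (2) \textbf{149} (1999), 1061--1077.

\bibitem{GMSW}
R.~Geoghegan, M.~L.~Mihalik, M.~Sapir and D.~T.~Wise, \emph{Ascending HNN extensions of finitely generated free groups are Hopfian}, Bull. London Math. Soc. \textbf{33} (2001), 292--298.

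\bibitem{GH}
D.~Groves and M.~Hull, \emph{Homomorphisms to acylindrically hyperbolic groups I: Equationally noetherian groups and families}, Trans. Amer. Math. Soc. \textbf{372} (2019), 7141--7190.

\bibitem{GL}
V.~Guirardel and G.~Levitt, \emph{Splittings and automorphisms of relatively hyperbolic groups}, Groups Geom. Dyn. \textbf{9} (2015), 599--663.

\bibitem{JL}
A.~Jaikin-Zapirain and M.~Linton, \emph{On the coherence of one-relator groups and their group algebras}, Ann. of Math. (2) \textbf{201} (2025), 909--959.

\bibitem{KAL}
J.~Kim, T.~Arap kyzy and D.~Lee, \emph{A recipe for constructing non-Hopfian relatively hyperbolic groups with Hopfian peripheral subgroups}, arXiv:2306.14215.

\bibitem{KKL}
J.~Kim, J.~Kim and Y.~Lee, \emph{A non-Hopfian ascending HNN-extension of a finitely presented Hopfian group}, arXiv:2512.09135.

\bibitem{KL}
J.~Kim and D.~Lee, \emph{A non-Hopfian relatively hyperbolic group with respect to a Hopfian subgroup}, arXiv:2304.10012.

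\bibitem{Levitt}
G.~Levitt, \emph{Automorphisms of hyperbolic groups and graphs of groups}, Geom. Dedicata \textbf{114} (2005), 49--70.

\bibitem{LM}
G.~Levitt and A.~Minasyan, \emph{Residual properties of automorphism groups of (relatively) hyperbolic groups}, Geom. Topol. \textbf{18} (2014), 2985--3023.

\bibitem{Linnell}
P.~A.~Linnell, \emph{On accessibility of groups}, J. Pure Appl. Algebra \textbf{30} (1983), 39--46.

\bibitem{Luck}
W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer-Verlag, Berlin, 2002.

\bibitem{Moioli}
C.~Moioli, \emph{Graphes de groupes et groupes co-hopfiens}, Ph.D. thesis, Universit\'e Toulouse III, 2013.

\bibitem{OAI}
OpenAI, \emph{A torsion-free hyperbolic group that is not residually finite}, preprint, 2026, available at github.com/openai/math.

\bibitem{Osin}
D.~V.~Osin, \emph{Peripheral fillings of relatively hyperbolic groups}, Invent. Math. \textbf{167} (2007), 295--326.

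\bibitem{ST}
H.~Sandhu and A.~Thom, \emph{An example of a non-sofic hyperbolic group}, arXiv:2610.24836.

\bibitem{SW}
M.~Sapir and D.~T.~Wise, \emph{Ascending HNN extensions of residually finite groups can be non-Hopfian and can have very few finite quotients}, J. Pure Appl. Algebra \textbf{166} (2002), 191--202.

\bibitem{Sela97}
Z.~Sela, \emph{Structure and rigidity in (Gromov) hyperbolic groups and discrete groups in rank 1 Lie groups. II}, Geom. Funct. Anal. \textbf{7} (1997), 561--593.

\bibitem{Sela99}
Z.~Sela, \emph{Endomorphisms of hyperbolic groups. I. The Hopf property}, Topology \textbf{38} (1999), 301--321.

\bibitem{Stallings}
J.~Stallings, \emph{Group theory and three-dimensional manifolds}, Yale University Press, New Haven, 1971.

\bibitem{WR}
R.~Weidmann and C.~Reinfeldt, \emph{Makanin--Razborov diagrams for hyperbolic groups}, Ann. Math. Blaise Pascal \textbf{26} (2019), 119--208.

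\bibitem{Wise}
D.~T.~Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud., vol.~209, Princeton University Press, Princeton, 2021.

\end{thebibliography}

\end{document}
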